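\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\DeclareMathOperator{\vol}{vol}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\vt}{v_{\mathrm{tet}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{The five smallest cusped hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a cusped hyperbolic 3-manifold of volume at most $2.05$, orientable or not, has an ideal triangulation with at most two tetrahedra. This identifies the five cusped manifolds of least volume. In particular, the successor of the Gieseking manifold is a non-orientable punctured-torus bundle of volume $1.8319\ldots$. It also shows, with no orientability assumption, that the figure-eight knot complement and its sister are the smallest manifolds with a torus cusp, and that their volume is the first limit volume.
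\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the work of J{\o}rgensen and Thurston \cite{Thu}, the volumes of hyperbolic 3-manifolds form a well-ordered set. Every class of such manifolds therefore has a least volume, a second least volume, and so on. One expects these to be realized by the manifolds that are simplest combinatorially. This paper confirms that expectation for the first five cusped manifolds. Hyperbolic manifolds here are complete, connected and of finite volume, and \emph{cusped} means non-compact. They are \emph{not} assumed to be orientable, so a cusp cross-section may be a torus or a Klein bottle.

Let $\vt=1.01494\ldots$ be the volume of the regular ideal tetrahedron. In 1987 Adams \cite{Ad87} proved that the Gieseking manifold, which is non-orientable and has volume $\vt$, is the unique smallest cusped manifold. Much more is now known for orientable manifolds. Cao and Meyerhoff \cite{CM} showed that the figure-eight knot complement and its sister, of volume $2\vt$, are the smallest orientable cusped manifolds. Gabai, Meyerhoff and Milley \cite{GMM09,GMM11,Mil} listed the ten of volume at most $2.848$. Gabai, Haraway, Meyerhoff, N.~Thurston and Yarmola \cite{GHMTY} listed the fourteen of volume at most $3.07$. To our knowledge, it has remained open which cusped manifold comes next after the Gieseking manifold.

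Our results all come from the following theorem.

\begin{theorem}\label{main}
Every cusped hyperbolic 3-manifold of volume at most $2.05$ has a topological ideal triangulation with at most two tetrahedra.
\end{theorem}

\begin{remarks}\hfill
\begin{enumerate}
\item For orientable manifolds, Theorem \ref{main} follows from the computer-assisted results just cited. We do not use them, and every estimate below is done by hand.
\item The constant $2.05$ is not optimized. What matters is that it exceeds $2\vt=2.02988\ldots$.
\end{enumerate}
\end{remarks}

The manifolds built from two ideal tetrahedra are known, so we obtain the following classification.

\begin{theorem}\label{five}
The cusped hyperbolic 3-manifolds of volume at most $2.05$ are the five in Table \ref{tab}. In particular, {\normalfont m001} is the unique cusped hyperbolic 3-manifold of second smallest volume.
\end{theorem}

\begin{table}[h]
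\centering
\begin{tabular}{|c|c|c|l|l|}\hline
Name & Volume & Orientable & Cusps & Description\\\hline
m000 & $1.01494\ldots$ & no & one Klein bottle & Gieseking manifold\\
m001 & $1.83193\ldots$ & no & one Klein bottle & punctured-torus bundle\\
m002 & $2.02988\ldots$ & no & two Klein bottles & two regular tetrahedra\\
m003 & $2.02988\ldots$ & yes & one torus & figure-eight sister\\
m004 & $2.02988\ldots$ & yes & one torus & figure-eight knot complement\\\hline
\end{tabular}
\medskip
\caption{The five smallest cusped manifolds, with their census names. The monodromy of m001 is $(u,v)\mapsto(2u+v,u)$.}\label{tab}
\end{table}

\begin{remarks}\hfill
\begin{enumerate}
\item The orientable lists constrain a non-orientable manifold through its double cover, but only up to volume $3.07/2=1.535$. The double covers of m001 and m002 lie beyond them.
\item Adams \cite{Ad88} showed that a manifold with $k$ cusps has volume at least $k\vt$. The main new case of Theorem \ref{five} is that of non-orientable manifolds with one cusp.
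\end{enumerate}
\end{remarks}

A Klein bottle cusp can be filled in only one way, so it does not give rise to a convergent sequence of volumes. Limit volumes come from torus cusps, which also occur in non-orientable manifolds. Theorem \ref{five} locates the first limit volume.

\begin{theorem}\label{limit}
Among all hyperbolic 3-manifolds, orientable or not, the following hold.
\begin{enumerate}
\item A manifold with a torus cusp has volume at least $2\vt$, with equality only for the figure-eight knot complement and its sister.
\item Only finitely many non-orientable manifolds, closed or cusped, have volume at most $2.05$.
\item The least accumulation point of the set of volumes is $2\vt$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not determine the smallest closed non-orientable manifold.
\end{remark}

The proof of Theorem \ref{main} has three steps. Fix a cusp of a manifold $N$ and lift its maximal neighborhood to a horoball packing of $\HH$. Number the orbits of pairs of horoballs by increasing distance, and let $2\log e_i$ be the distance for the $i$th orbit. An orbit of sets of three horoballs is a \emph{triple}, and its \emph{type} records the orbits of its three pairs. We call a triple \emph{mixed} if its type is $(1,1,2)$ or $(1,2,2)$. We call it \emph{equilateral} if its type is $(i,i,i)$ with $i\le 2$ and $e_i<1.3$.

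The first step shows that a manifold with few such triples is not small.

\begin{theorem}\label{volume}
Suppose that $N$ has no equilateral triple. Then $\vol(N)>2.05$ in each of the following cases:
\begin{enumerate}
\item $e_2\ge 4/3$;
\item $N$ has at most two mixed triples;
\item $N$ has exactly three mixed triples and at least two cusps.
\end{enumerate}
\end{theorem}

The other two steps are topological. Triples of type $(i,i,i)$ do not occur in orientable manifolds \cite{GMM09}, but they do occur in general.

\begin{theorem}\label{equi}
If $N$ has an equilateral triple, then either $N$ is the Gieseking manifold, or $N$ has two cusps and an ideal triangulation with two tetrahedra.
\end{theorem}

\begin{theorem}\label{mixed}
Suppose that $e_2\le 4/3$, and that $N$ has no equilateral triple and at least three mixed triples. Then either $N$ has an ideal triangulation with two tetrahedra, or $N$ has exactly three mixed triples and at least two cusps.
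\end{theorem}

The framework comes from \cite{CM,GMM09,GMM11}. This includes the numbers $e_i$, the area bounds from discs whose overlaps are counted by triples, the inflation of the cusp, and the handle structures built from triples. In \cite{GMM09} those structures have equally many 1-handles and 2-handles. They have to be enumerated, and their Dehn fillings have to be analyzed.

We go one triple further. Two edges and three triangles give positive Euler characteristic, so a sphere appears in the boundary and no filling needs to be analyzed. The only other boundary component that can appear is made of two triangles. Lemma \ref{two} classifies such components, and it also handles the equilateral triples.

\section{Horoballs and triples}

In this section we fix notation and state the results that we quote in the proof of Theorem \ref{main}.

\subsection{Edges and triangles}

Let $N=\HH/\Gamma$ be cusped. Choose one cusp and enlarge its horoball neighborhood, ignoring any other cusps, until it touches itself. Its preimage is a $\Gamma$-orbit of horoballs with disjoint interiors. Their points at infinity will be called \emph{centers}. For distinct centers $p,q$ whose horoballs are at distance $d$, put $\lambda(p,q)=\exp(d/2)\ge1$.

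We use the upper half-space $\{(z,t):t>0\}$, with $\{t\ge1\}$ as one of the horoballs. Its stabilizer $\Gamma_\infty$ acts freely on $\mathbb C$ by Euclidean isometries. The quotient $T$ is a flat torus or Klein bottle, and we write $\alpha$ for its area. The horoball at a finite center $p$ has Euclidean diameter $\lambda(\infty,p)^{-2}$, and the standard formula for the distance between horoballs reads
\begin{equation}\label{dist}
|p-q|=\frac{\lambda(p,q)}{\lambda(\infty,p)\,\lambda(\infty,q)}.
\end{equation}

\begin{definition}
An \emph{edge} is a geodesic joining two centers. A \emph{triangle} is an ideal triangle spanned by three centers. The $\Gamma$-orbits of edges are the \emph{classes} $1,2,3,\dots$, numbered so that their values of $\lambda$ satisfy
\[1=e_1\le e_2\le e_3\le\cdots.\]
Ties are broken arbitrarily. A finite center $p$ has the class of the edge $(\infty,p)$. A \emph{triple} is a $\Gamma$-orbit of triangles, and its \emph{type} is the list of the classes of its sides.
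\end{definition}

Applying \eqref{dist} to centers of class 1 shows that every nontrivial translation in $\Gamma_\infty$ has length at least $1$.

\begin{lemma}[Orbit count]\label{free}
No nontrivial element of $\Gamma$ preserves an edge or a triangle. There are exactly two $\Gamma_\infty$-orbits of centers of each class. The group $\Gamma_\infty$ acts freely on unordered pairs $\{p,q\}$ of distinct finite centers, and the triangle $(\infty,p,q)$ belongs to a given triple for exactly three orbits of pairs.
\end{lemma}

\begin{proof}
An element preserving an edge fixes the point midway between its two horoballs. An element preserving a triangle fixes its incenter. Both are trivial, since $\Gamma$ acts freely. As $\Gamma$ is transitive on centers, each end of an edge, and each vertex of a triangle, gives one $\Gamma_\infty$-orbit when moved to $\infty$. These orbits are distinct because the stabilizers are trivial.
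\end{proof}

In particular, the edges can be oriented $\Gamma$-invariantly. We fix such orientations.

\subsection{Quoted results}

We use Thue's circle packing bound in the following form. If a flat torus or Klein bottle contains $k$ points whose lifts to the plane are pairwise at least $d$ apart, then its area is at least $k\sqrt3\,d^2/2$. We also need two theorems on cusps.

\begin{theorem}[{\cite{Bor,Mey,Ad88}}]\label{density}
If some horoball cusp neighborhoods in $N$ have disjoint embedded interiors and total boundary area $A$, then $\vol(N)\ge \vt A/\sqrt3$.
\end{theorem}

\begin{theorem}[Adams {\cite{Ad87,Ad02}}]\label{adams}\hfill
\begin{enumerate}
\item The Gieseking manifold is the only cusped hyperbolic 3-manifold of volume at most $\vt$.
\item If the boundary of a maximal cusp in an orientable hyperbolic 3-manifold carries an essential loop of length $1$, then the manifold is the figure-eight knot complement.
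\end{enumerate}
\end{theorem}

\section{Volume estimates}

This section proves Theorem \ref{volume}. We bound the volume in terms of $\alpha$, and then bound $\alpha$ in terms of the number of mixed triples. Throughout, put
\[a=e_2,\qquad \phi(u)=u-1-\log u,\qquad \kappa=\frac{2\sqrt2}{3}=0.9428\ldots.\]

\subsection{Inflating the cusp}

\begin{lemma}[Inflation]\label{inflate}
For every $E\ge1$,
\[\vol(N)\ge \frac{\alpha E^2}{2}-\pi\sum_{e_i<E}\phi\!\left(\frac{E^2}{e_i^2}\right).\]
\end{lemma}

\begin{proof}
Let $D$ be the set of points that are strictly closer, in signed distance, to the horoball at $\infty$ than to any other horoball. Then $D/\Gamma_\infty$ embeds in $N$. The complement of $D$ is a union of Euclidean half-balls, one of radius $1/e_i$ at each center of class $i$.

The region $\{t>1/E\}/\Gamma_\infty$ has volume $\alpha E^2/2$. A half-ball of radius $1/e_i$ meets $\{t>1/E\}$ only if $e_i<E$, and then the intersection has volume
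\[\int_{1/E}^{1/e_i}\pi\,(e_i^{-2}-t^2)\,\frac{dt}{t^3}=\frac\pi2\,\phi\!\left(\frac{E^2}{e_i^2}\right).\]
By Lemma \ref{free} we must subtract two of these for each class.
\end{proof}

\subsection{The area of the cusp}

\begin{lemma}[Lens]\label{lens}
Suppose that two discs have radii $r,s>0$ with $r+s\le\sigma$, and that their centers are $d\le\sigma$ apart. Then their intersection has area at most $\kappa\sigma^2(1-d/\sigma)^{3/2}$.
\end{lemma}

\begin{proof}
We may assume $d<r+s$. Put the centers at $(0,0)$ and $(d,0)$ in the $(u,v)$-plane. The intersection lies in the region
\[d-s+\frac{v^2}{2s}\le u\le r-\frac{v^2}{2r},\]
whose area is $\frac43\sqrt{2rs/(r+s)}\,(r+s-d)^{3/2}$. Now use $2rs/(r+s)\le (r+s)/2\le\sigma/2$.
\end{proof}

\begin{lemma}[Area]\label{area}
Suppose that $a\le 4/3$, and that $N$ has no equilateral triple and at most $m$ mixed triples. Let $E_0=\min(e_3,\sqrt2)$ and $a\le E\le E_0$. Put
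\[r_1=\frac E2,\qquad r_2=\frac Ea-\frac E2,\qquad
r_3=\begin{cases}1/E-E/2&\text{if }E=E_0,\\0&\text{otherwise,}\end{cases}\]
and put $X=(1-1/E)^{3/2}$ and $Y=(1-a/E)^{3/2}$. Then
\[\alpha\ge 2\pi(r_1^2+r_2^2+r_3^2)-m\kappa E^2\left(Y+\frac{2X}{a^2}\right).\]
\end{lemma}

\begin{proof}
For $i=1,2,3$, place an open disc of radius $r_i$ at every center of class $i$. Every integer $k\ge0$ satisfies $k-\binom k2\le1$. Integrating over $T$ and using Lemma \ref{free}, we find that $\alpha$ is at least $2\pi\sum r_i^2$ minus the total area of the pairwise intersections, counted once for each $\Gamma_\infty$-orbit of pairs.

The discs of class 3 meet no others. Indeed, they are nonempty only when $E=e_3$, and then
\[r_1+r_3=\frac1E,\qquad r_2+r_3\le\frac1{aE},\qquad 2r_3\le\frac1{E^2}.\]
The second inequality is equivalent to $(E-1/E)(1-1/a)\ge0$, and the third to $(E-1)(E^2+E-1)\ge0$. By \eqref{dist}, the right-hand sides are lower bounds for the distances between the corresponding centers.

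For $i,j\le2$ we have $r_i+r_j\le E/(e_ie_j)$. This is an equality unless $i=j=2$, when it reduces to $(1-1/a)^2\ge0$. By \eqref{dist}, discs at $p$ and $q$ can therefore meet only if $\lambda(p,q)<E\le e_3$. In that case all sides of $(\infty,p,q)$ have class 1 or 2.

Type $(1,1,1)$ is excluded by hypothesis. If the type is $(2,2,2)$, then $a\ge1.3$, and the discs are disjoint because
\[2r_2=\frac{E(2-a)}a\le\frac{0.7\sqrt2}a<\frac1a=|p-q|.\]
So only mixed triples contribute, and each contributes three orbits of pairs.

Apply Lemma \ref{lens} with $\sigma=E/(e_ie_j)$, so that $d/\sigma=\lambda(p,q)/E$. Write $w=a^{-2}$. A triple of type $(1,1,2)$ contributes at most $\kappa E^2(Y+2wX)$. A triple of type $(1,2,2)$ contributes at most $\kappa E^2(w^2X+2wY)$. The first bound is at least the second, since $X\ge Y$ gives
\[(2w-w^2)X+(1-2w)Y\ge(1-w^2)Y\ge0.\qedhere\]
\end{proof}

\subsection{Manifolds with few triples}

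Since $(u-1)/u^3\le 4/27$ for $u\ge1$, we have
\begin{equation}\label{elem}
(1-1/u)^{3/2}\le 0.385\,(u-1)\qquad(u\ge1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{volume}]
\emph{Case} (i). There is no triple of type $(1,1,1)$. By \eqref{dist}, the centers of class 1 are therefore at least $e_2\ge4/3$ apart. Thue's bound gives $\alpha\ge\sqrt3\,(4/3)^2$. Lemma \ref{inflate} with $E=4/3$ then gives
\[\vol(N)\ge\frac{\sqrt3}2\left(\frac43\right)^4-\pi\phi\!\left(\frac{16}9\right)>2.737-0.636>2.1.\]
In the other two cases we may now assume $a\le4/3$.

\smallskip
\emph{Case} (ii). Take $E=E_0$ and $m=2$ in Lemma \ref{area}. Put $y=E/a$, so that $1\le y\le E\le\sqrt2$. Lemma \ref{inflate} gives $\vol(N)\ge\Phi(y)$, where
\begin{align*}
\Phi(y)={}&\pi\left[\frac{E^4}4+E^2\Big(y-\frac E2\Big)^2+\Big(1-\frac{E^2}2\Big)^2-\phi(E^2)-\phi(y^2)\right]\\
&-\kappa E^4\Big(1-\frac1y\Big)^{3/2}-2\kappa E^2Xy^2.
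\end{align*}

We first show that $\Phi(y)\ge\Phi(1)$, with $E$ fixed. The inequality $\log y\ge(y-1)-(y-1)^2/2$ gives $\phi(y^2)\le2(y-1)^2$. Use this, and apply \eqref{elem} with $u=y$ and with $u=E$. For $y>1$ we obtain
\[\frac{\Phi(y)-\Phi(1)}{E^2(y-1)}\ge
\pi\left[y+1-E-\frac{2(y-1)}{E^2}\right]-0.385\,\kappa\left[E^2+2(E-1)(y+1)\right].\]
The first bracket is non-increasing in $y$, so it is at least $1-2(E-1)/E^2\ge1/2$. The second bracket is at most $E^2+2(E^2-1)\le4$. The right-hand side is thus at least $\pi/2-1.54\,\kappa>0$.

It remains to bound $\Phi(1)$. With $x=E-1$,
\[\Phi(1)=\pi\left[\tfrac34E^4-E^3-E^2+2+2\log E\right]-2\kappa\sqrt E\,x^{3/2}.\]
The polynomial part of the bracket equals $\frac34-2x+\frac12x^2+2x^3+\frac34x^4$. Also
\[2\log E\ge 2x-x^2+\tfrac23x^3-\tfrac12x^4.\]
So the bracket is at least $\frac34-\frac12x^2+\frac83x^3$. Since $2\kappa\sqrt E<\frac94$ and $\frac{8\pi}3>3+\frac{16}3$, we get
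\[\Phi(1)\ge\frac{3\pi}4+\left(3x^3-\frac\pi2x^2\right)+\left(\frac{16}3x^3-\frac94x^{3/2}\right).\]
On $x\ge0$, the first parenthesis is smallest at $x=\pi/9$. The second is a quadratic in $x^{3/2}$. Minimizing them separately gives
\[\Phi(1)\ge\frac{3\pi}4-\frac{\pi^3}{486}-\frac{243}{1024}>2.356-0.064-0.238>2.05.\]

\smallskip
\emph{Case} (iii). Take $E=a$ and $m=3$ in Lemma \ref{area}, and discard $r_3$. With $x=a-1$, inequality \eqref{elem} gives
\[\alpha\ge\pi(1+x^2)-6\kappa X\ge\pi+\pi x^2-2.18\,x\ge\pi-\frac{2.18^2}{4\pi}>2.76.\]
Enlarge a second cusp until it touches itself or the first one. If its horoball is normalized to be $\{t\ge1\}$, then it is tangent to a horoball of diameter $1$, whose translates have disjoint interiors. By Thue's bound, the second cusp has boundary area at least $\sqrt3/2$. Theorem \ref{density} now gives
\[\vol(N)>0.585\,(2.76+0.866)>2.1.\qedhere\]
\end{proof}

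\section{Complexes of short triangles}

In this section we prove Theorems \ref{equi} and \ref{mixed}, and then Theorem \ref{main}. We show that the relevant triangles form an embedded 2-complex, and we study the boundary of its neighborhood.

We fix one of the following collections of triples:
\begin{itemize}
\item a single equilateral triple; or
\item three or four mixed triples, in which case we assume $e_2\le4/3$.
\end{itemize}
Let $\widetilde K\subset\HH$ be the union of their triangles, and let $K$ be its image in $N$. If $n$ classes and $m$ triples are involved, then $(n,m)$ is $(1,1)$, $(2,3)$ or $(2,4)$. In each case, Lemma \ref{free} shows that \emph{every edge of $\widetilde K$ lies on at least three triangles of $\widetilde K$}.

\subsection{The complex is embedded}

\begin{lemma}[Visual angle]\label{angle}
Let $p,q,r$ be distinct finite centers. Let $\theta\in[0,\pi]$ be the Euclidean angle subtended at $r$ by $p$ and $q$. Then $2\sin(\theta/2)\le\lambda(p,q)\lambda(\infty,r)$.
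\end{lemma}

\begin{proof}
By \eqref{dist}, the distances $|p-q|$, $|p-r|$, $|q-r|$ are proportional to
\[s=\lambda(p,q)\lambda(\infty,r),\qquad u=\lambda(p,r)\lambda(\infty,q),\qquad v=\lambda(q,r)\lambda(\infty,p).\]
Since $u,v\ge1$, the law of cosines gives $s^2=(u-v)^2+4uv\sin^2(\theta/2)\ge4\sin^2(\theta/2)$.
\end{proof}

\begin{lemma}[Embedding]\label{embed}
Two distinct triangles of $\widetilde K$ are either disjoint or meet exactly in a common side.
\end{lemma}

\begin{proof}
All edges of $\widetilde K$ have $\lambda\le4/3$. If two of them crossed, we could move one to $(\infty,r)$ and apply Lemma \ref{angle} with $\theta=\pi$. This would give $2\le16/9$. So edges do not cross.

Suppose that an edge meets a triangle of which it is not a side. It does not lie in the plane of the triangle, since it would then cross a side. Move the edge to $(\infty,r)$. The triangle now projects to a Euclidean triangle with $r$ in its interior. The angles subtended at $r$ by the three sides add up to $2\pi$.

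In the equilateral case, Lemma \ref{angle} shows that each angle is less than $2\pi/3$, because $1.3^2<\sqrt3$. In the mixed case, a side of class 1 subtends less than $\pi/2$, because $4/3<\sqrt2$. The other two sides each subtend less than $3\pi/4$, because $16/9<2\sin(3\pi/8)$. In both cases the sum is less than $2\pi$, a contradiction.

Now take two distinct triangles that meet. If no side of either met the other, their intersection would be open and closed in the intersection of their planes. The interior of an ideal triangle would then contain a complete geodesic, which is impossible. So they share a side. If they met elsewhere too, they would be coplanar and would have crossing sides.
\end{proof}

\subsection{The boundary surface}

By Lemmas \ref{free} and \ref{embed}, $K$ is an embedded complex with $n$ edges and $m$ triangles. Choose a closed horoball neighborhood $C$ of our cusp, so small that $K$ meets it in the product of a graph and a ray. The graph lies in $\partial C\cong T$ and has straight edges. Let $W$ be the union of $C$ with a thin regular neighborhood of $K$, and let $F=\partial W$.

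The closed two-sided surface $F$ has three kinds of pieces.
\begin{itemize}
\item There are two \emph{hexagons} for each triangle of $K$, one on each side of it. Each is a truncated copy of the triangle.
\item There is a \emph{strip} along an edge for each gap between consecutive triangles around that edge.
\item The \emph{lakes} are the components of $F\cap\partial C$.
\end{itemize}
We call a boundary circle of a lake a \emph{shore}. It runs alternately along hexagons and strips. Its \emph{degree} is the number of hexagon corners that it passes.

Form a closed surface $S$ by taking one triangle for each hexagon, and gluing two sides whenever a strip joins them. The gluings respect the classes and orientations of the edges. The vertices of $S$ correspond to the shores and have the same degrees. Removing small discs about the vertices of $S$ gives the union of the hexagons and strips.

In $\HH$, every lifted hexagon runs along a triangle of $\widetilde K$. Every lifted shore lies on a horosphere, whose center is the corresponding vertex of the adjacent triangles.

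\begin{lemma}[Basic properties]\label{basic}\hfill
\begin{enumerate}
\item Two lifted hexagons joined by a lifted strip run along distinct triangles.
\item A shore that is null-homotopic in $N$ has degree at least $3$.
\item Each component of $S$ has an even number of triangles, and each component of $F$ contains a hexagon.
\item We have $\chi(F)=2(m-n)$, and no component of $F$ is a projective plane.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because every edge lies on more than one triangle. A null-homotopic shore lifts to a closed path that follows straight segments in a horosphere. Consecutive segments are distinct by (i), so there are at least three. This proves (ii).

For (iii), the sides of the triangles of $S$ are glued in pairs, and every lake or strip is adjacent to a hexagon. For (iv), truncating $W$ gives $T\times[0,1]$ with $n$ 1-handles and $m$ 2-handles attached. This manifold has Euler characteristic $m-n$ and boundary $T\sqcup F$. Finally, a two-sided projective plane would give an orientation-reversing element of order two in $\Gamma$.
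\end{proof}

\begin{lemma}[Spheres]\label{sphere}
A sphere component $\Sigma$ of $F$ bounds a ball whose interior misses $W$, and contains at least four hexagons. If it contains at most six, then its lakes are discs, and the corresponding part of $S$ is the boundary of a tetrahedron or of a triangular bipyramid.
\end{lemma}

\begin{proof}
Since $N$ is irreducible, $\Sigma$ bounds a ball. This ball cannot contain the connected non-compact set $W$.

Let $S'$ be a component of $S$ coming from $\Sigma$, with $f$ triangles. It is a planar surface capped off by discs, so it is a sphere with $2+f/2$ vertices. These have degree at least $3$ by Lemma \ref{basic}(ii). Hence $3f\ge3(2+f/2)$, that is, $f\ge4$.

Suppose that $\Sigma$ has at most six hexagons. Then $S'$ is the only such component, so the lakes are discs and $f\in\{4,6\}$. As $\Sigma$ lifts homeomorphically to $\HH$ and edges have distinct endpoints, $S'$ has no loops.

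Two edges with the same endpoints would divide $S'$ into two bigons, each with an interior vertex. There are at most five vertices, so one bigon would have exactly one interior vertex. That bigon would consist of two triangles, and its interior vertex would have degree at most $2$. This is impossible. So $S'$ is a simplicial sphere with four or five vertices, as claimed.
\end{proof}

\subsection{Components with two hexagons}

We recall two standard facts.

First, an embedded two-sided $\pi_1$-injective torus or Klein bottle in $N$ cuts off a product neighborhood of an end. If the surface is a component of $F$, this end is not our chosen cusp. Otherwise $W$ would lie in the product neighborhood, and the edges would be properly homotopic into the cusp.

Second, the Klein bottle group has only one epimorphism to $\mathbb Z$, up to sign. It sends one-sided simple closed curves to $\pm1$, and two-sided ones to $0$ or $\pm2$.

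\begin{lemma}[Two hexagons]\label{two}
Let $F'$ be a component of $F$ with $\chi(F')=0$ and exactly two hexagons. Let $t_1,t_2$ be the corresponding triangles of $S$. Then one of the following holds.
\begin{itemize}
\item[(A)] There is a combinatorial isomorphism $\rho\colon t_1\to t_2$ that carries each side to the side to which it is glued, reversing its orientation.
\item[(B)] There are a glide reflection $g\in\Gamma_\infty$ and a center $p$ such that $(\infty,p,g^2p)$ and $(p,gp,g^2p)$ are triangles of $\widetilde K$.
\item[(C)] The surface $F'$ is a Klein bottle that cuts off another cusp of $N$. It has a single lake, which is a disc.
\end{itemize}
\end{lemma}

\begin{proof}
The surface $S'=t_1\cup t_2$ is connected by Lemma \ref{basic}(iii). If it has $\nu$ vertices, then $\chi(S')=\nu-1$, so $\nu\le3$. The two hexagons and three strips together have Euler characteristic $-1$. So the lakes of $F'$ have total Euler characteristic $1$, and one of them is a disc.

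Let $\widetilde F'$ be a component of the preimage of $F'$ in $\HH$. Its stabilizer $H$ is the image of $\pi_1(F')$ in $\Gamma$. If $F'$ is not $\pi_1$-injective, then $H$ is torsion-free and virtually cyclic, hence trivial or infinite cyclic. By the triangles of $\widetilde F'$ we mean those along which its hexagons run.

\smallskip
\emph{Case 1: $\nu=1$.} The disc is the only lake, and $F'\cong S'$. If $S'$ is a torus, then it is a parallelogram cut along a diagonal, with opposite sides identified. The half-turn of the parallelogram gives (A). If $F'$ is a $\pi_1$-injective Klein bottle, then (C) holds.

Suppose that $F'$ is a Klein bottle that is not $\pi_1$-injective. The vertices of the triangles of $\widetilde F'$ form one $H$-orbit, so $H=\langle h\rangle$ is infinite cyclic. Label the lifted lakes by integers, so that $h$ adds $1$ to the labels.

Each edge of $S'$ is a simple closed curve, so the labels at the ends of a lifted strip differ by at most $2$. They are distinct, because an edge has distinct endpoints. Thus every lifted hexagon has labels $j,j+1,j+2$ for some $j$. The two hexagons joined by a strip with labels $j,j+2$ then run along the same triangle. This contradicts Lemma \ref{basic}(i).

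\smallskip
\emph{Case 2: $\nu\ge2$.} We claim that every shore other than that of the disc is essential in $N$. The degrees add up to $6$, and the shore of the disc has degree at least $3$. If $\nu=3$, the other two shores have degree at most $2$, so they are essential by Lemma \ref{basic}(ii). If $\nu=2$, the other lake has one boundary circle and Euler characteristic $0$, so it is a M\"obius band. Its shore is the square of an orientation-reversing loop, which is nontrivial because $\Gamma$ is torsion-free. This proves the claim. Call the corresponding vertices and corners of $S'$ \emph{essential}.

Each lift of an essential shore to $\widetilde F'$ is preserved by a nontrivial element of $H$, which also preserves its horosphere. So $F'$ cannot cut off a different cusp, and it is not $\pi_1$-injective. Hence $H$ is infinite cyclic. Any two nontrivial subgroups of $H$ intersect nontrivially, while no nontrivial element fixes two centers. So all these lifts lie on one horosphere. We move its center to $\infty$, so that $H\subset\Gamma_\infty$.

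Every essential corner now lifts to $\infty$, so each of $t_1,t_2$ has at most one. Suppose that both have one. The two sides opposite these corners are the only sides with no essential endpoint, so they are glued to each other. Lifted triangles adjacent along them then have the same third vertex $\infty$, contrary to Lemma \ref{basic}(i).

So there is exactly one essential corner, say in $t_1$. It follows that $\nu=2$ and that the shore of the M\"obius lake has degree $1$. The core of this lake is one-sided both in $T$ and in $F'$. It therefore represents a glide reflection $g$ that generates $H$, and the shore represents $g^{\pm2}$.

The two sides of $t_1$ at the essential corner are glued to each other, and $t_1$ has a lift $(\infty,p,g^2p)$. Its third side is glued to $t_2$. All corners of $t_2$ lie at the disc lake, so the adjacent lift of $t_2$ is $(p,g^jp,g^2p)$ for some $j$. The two remaining sides of $t_2$ are glued to each other, so their lifts are $H$-equivalent. Thus $|j|=|j-2|$. Hence $j=1$, and (B) holds.
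\end{proof}

\subsection{Equilateral triples}

\begin{proof}[Proof of Theorem \ref{equi}]
Build $K$ from one equilateral triple, of type $(i,i,i)$. By Lemma \ref{basic}, $F$ is connected, has two hexagons and has $\chi(F)=0$. We go through the outcomes of Lemma \ref{two}.

In outcome (A), $t_1$ and $t_2$ are copies of the same triangle, so $\rho$ may be regarded as a symmetry of that triangle. No side is glued to its own copy. Otherwise two consecutive triangles around an edge would differ by an element preserving that edge, contrary to Lemmas \ref{free} and \ref{basic}(i). So $\rho$ permutes the sides cyclically. Then $\rho^3$ is the identity, yet it reverses the orientation of each side. This is a contradiction.

In outcome (B), equation \eqref{dist} shows that the translation $g^2$ has length $1/e_i\le1$. Its length is therefore exactly $1$. Since $T$ is a Klein bottle, our cusp has connected preimage in the orientation cover $M$ of $N$. This preimage is covered by the same horoballs, so it is a maximal cusp of $M$. By Theorem \ref{adams}(ii), $M$ is the figure-eight knot complement. Hence $\vol(N)=\vt$, and $N$ is the Gieseking manifold by Theorem \ref{adams}(i).

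In outcome (C), $N$ is the union of $W$ and a product neighborhood of a second cusp, and the only lake is a disc. Coning $t_1$ and $t_2$ to the second cusp gives an ideal triangulation of $N$ with two tetrahedra.
\end{proof}

\subsection{Mixed triples}

\begin{proof}[Proof of Theorem \ref{mixed}]
Suppose first that there are at least four mixed triples, and build $K$ from four of them. Then $\chi(F)=4$, so $F$ has at least two sphere components. There are only eight hexagons. By Lemma \ref{sphere}, $F$ consists of two tetrahedral spheres with disc lakes, each bounding a ball. So $K$ is the 2-skeleton of an ideal triangulation of $N$ with two tetrahedra.

Now suppose that there are exactly three mixed triples, and build $K$ from them. Then $\chi(F)=2$, so $F$ has a sphere component $\Sigma$. If $\Sigma$ has six hexagons, then $F=\Sigma$, and $N$ is obtained by pairing the faces of an ideal triangular bipyramid. Dividing the bipyramid gives two tetrahedra.

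We may therefore assume that $\Sigma$ has four hexagons. The rest of $F$ is one component $F'$, with two hexagons and $\chi(F')=0$. Outcome (C) of Lemma \ref{two} gives a second cusp, which is what we want. It remains to exclude (B) and (A).

\smallskip
\emph{Excluding} (B). Let $i$ be the class of $(\infty,p)$ and let $j$ be the other element of $\{1,2\}$. The triangle $(\infty,p,g^2p)$ is mixed, so $(p,g^2p)$ has class $j$. The triangle $(p,gp,g^2p)$ is mixed, so its equivalent sides $(p,gp)$ and $(gp,g^2p)$ have class $i$. Hence $(\infty,p,gp)$ has type $(i,i,i)$. If $i=2$, then $1\le|g^2p-p|=1/e_2^2$. So $e_i=1$ in either case, and we have found an equilateral triple, contrary to hypothesis.

\smallskip
\emph{The tetrahedron.} To exclude (A) we must identify $t_1$ and $t_2$. A lift of $\Sigma$ gives four centers that span four mixed triangles of $\widetilde K$, which we call faces. There are only three triples, so some $h\in\Gamma$ carries one face to another. By Lemma \ref{free}, $h$ does not preserve their common edge. We can therefore name the centers so that $h$ carries $(p_0,p_1,p_2)$ to $(p_1,p_2,p_3)$ as sets, with $hp_0=p_1$.

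Suppose that $hp_2=p_2$. Then $hp_1=p_3$, and the three edges at $p_2$ have the same class. The three faces at $p_2$ are mixed, so all sides of $(p_0,p_1,p_3)$ have the other class. This is impossible, since that face is mixed too. Hence
\[hp_0=p_1,\qquad hp_1=p_2,\qquad hp_2=p_3.\]

The two faces paired by $h$ use both hexagons of one triangle of $K$. Suppose that the other two faces were also equivalent. Then the two hexagons of each triangle of $K$ would lie in the same component of $F$. Going around an edge of $K$, we see that all hexagons along that edge would lie in one component. But every mixed triangle is attached to both edges of $K$, so $F$ would be connected, which it is not.

So the other two faces belong to the two remaining triples. Thus $t_1$ and $t_2$ come from the hexagons on the far sides of $(p_0,p_1,p_3)$ and $(p_0,p_2,p_3)$, respectively.

\smallskip
\emph{Excluding} (A). As ordered pairs, $h^2(p_0,p_1)=(p_2,p_3)$ and $h(p_0,p_2)=(p_1,p_3)$. These two pairs of edges have different classes, since $(p_0,p_1,p_2)$ is mixed. One of the two classes does not contain $(p_0,p_3)$, and so it occurs exactly once in $t_1$ and exactly once in $t_2$.

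The map $\rho$ must match those two sides and reverse their orientation. So either $\rho(p_0,p_1)=(p_3,p_2)$ or $\rho(p_1,p_3)=(p_2,p_0)$. In both cases $\rho$ carries the side $(p_0,p_3)$ of $t_1$ to the side $(p_0,p_3)$ of $t_2$. These two sides are therefore joined by a strip of $F'$.

The edge $(p_0,p_3)$ has trivial stabilizer, so this strip lifts to one between the triangles $(p_0,p_1,p_3)$ and $(p_0,p_2,p_3)$. The same two triangles are joined on their near sides by a strip of the lift of $\Sigma$. They are thus the only triangles of $\widetilde K$ on this edge. This is a contradiction, because every edge lies on at least three.
\end{proof}

\subsection{Two tetrahedra suffice}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\vol(N)\le2.05$ and choose a cusp. If there is an equilateral triple, we are done by Theorem \ref{equi}, since the Gieseking manifold is built from one tetrahedron. Otherwise, parts (i) and (ii) of Theorem \ref{volume} show that $e_2<4/3$ and that there are at least three mixed triples. Theorem \ref{mixed} applies, and its second alternative is excluded by Theorem \ref{volume}(iii).
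\end{proof}

\section{Applications}

\subsection{The five smallest manifolds}

\begin{proof}[Proof of Theorem \ref{five}]
Exactly five cusped hyperbolic 3-manifolds have a topological ideal triangulation with at most two tetrahedra \cite[Theorem 1.1 and Table 1]{Bur}. They are the census manifolds m000, \dots, m004 of \cite{CHW}, whose volumes and cusps are given in Table \ref{tab}. All five have volume less than $2.05$. By Theorem \ref{main}, there are no others.
\end{proof}

\subsection{The first limit volume}

We use the J{\o}rgensen--Thurston theorem for orientable manifolds \cite[Chapters 5 and 6]{Thu}, \cite[Chapter E]{BP}. It says that any sequence of distinct orientable hyperbolic 3-manifolds of bounded volume has a subsequence $M_k$ with the following properties.
\begin{itemize}
\item With base points in the thick parts, $M_k$ converges geometrically to a cusped manifold $M$, and $\vol(M_k)\to\vol(M)$.
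\item Each $M_k$ is a Dehn filling of $M$ on a fixed nonempty set of cusps, along slopes whose lengths tend to infinity.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{limit}]
Part (i) is read off from Theorem \ref{five}.

For (ii), suppose that there are infinitely many non-orientable manifolds $N_k$ of volume at most $2.05$. Write $N_k=M_k/\sigma_k$, where $M_k$ is the orientation cover. Isometry groups are finite, so we may assume that the $M_k$ are distinct and converge to $M$ as above. The involutions $\sigma_k$ preserve the thick parts. After passing to a subsequence, they converge to an orientation-reversing isometric involution $\sigma$ of $M$. For large $k$, $\sigma$ preserves the set of filled cusps and the set of filling slopes.

If $\sigma_k$ moves a point by $\delta$, then that point lies on an essential loop of length $2\delta$ in $M_k$. This loop is the lift of the square of an orientation-reversing loop in $N_k$. So $\sigma_k$ moves every point by at least its injectivity radius, and $\sigma$ acts freely.

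If $\sigma$ preserved a filled cusp, it would act on the homology of that cusp with eigenvalues $1$ and $-1$. It would then preserve only two slopes there, although the filling slopes become arbitrarily long. So $\sigma$ exchanges the filled cusps in pairs. The quotient $M/\sigma$ is therefore non-orientable, has a torus cusp, and has volume at most $2.05$. This contradicts Theorem \ref{five}.

For (iii), an accumulation point below $2\vt$ would, by (ii), be a limit of volumes of distinct orientable manifolds. It would then be the volume of an orientable cusped manifold, contrary to (i). On the other hand, the volumes of the hyperbolic Dehn fillings of the figure-eight knot complement accumulate at $2\vt$ from below \cite{Thu}.
\end{proof}

\end{document}
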